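\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,total={6in,9in}]{geometry}
\def\R{{\mathbb R}}
\def\D{{\bf D}}
\def\V{{\mathcal V}}
\def\Q{{\mathcal Q}}
\def\C{{\mathcal C}}
\def\Dis{{\mathcal D}}
\def\Ao{\mathring{A}}
\def\dv{\operatorname{div}}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\begin{document}
\title{\sc Existence of a global weak solution to a three-dimensional fluid-vesicle interaction problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the motion of a vesicle in a viscous fluid in three dimensions. The fluid obeys the Stokes equations. The vesicle is bounded by a locally inextensible fluid membrane with the Canham-Helfrich bending energy and zero spontaneous curvature. Membrane viscosity and a viscosity contrast are allowed. Solutions to such problems have been known for short times, or for shapes close to a local energy minimizer. We prove that a weak solution exists for all time whenever the initial membrane is a smooth embedded sphere with Willmore energy below $8\pi$. This class contains vesicles of every reduced volume. The membrane never touches itself, has H\"older continuous curvature at almost every time, and approaches an equilibrium shape along a sequence of times. The proof combines a time discretization by operator splitting, whose structure step is a stopped Willmore flow, with an estimate of the maximal curvature by the viscous dissipation. To our knowledge, this is the first global existence result for three-dimensional sharp-interface vesicle hydrodynamics away from equilibrium.
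\end{abstract}

\section{Introduction}
This paper concerns a moving boundary fluid-structure interaction (FSI) problem in which the structure is a closed lipid membrane, with viscous incompressible fluid on both sides. The membrane resists bending and local changes of area, but it flows tangentially like a two-dimensional fluid. It therefore has no reference configuration, and its elastic energy depends only on its current shape.

Such membranes bound vesicles, the basic mechanical model of red blood cells. Their bending energy goes back to Canham \cite{Canham} and Helfrich \cite{Helfrich}. At the size of a cell inertia is negligible, and the standard dynamic model couples this energy to the Stokes equations, see \cite{AD,VRBZ} and, for a version with inertia, \cite{BGN}.

The existence theory for these models is local or perturbative. Cheng, Coutand and Shkoller \cite{CCS} obtained short-time solutions for a Navier-Stokes fluid bounded by a shell with Willmore energy. Local results for fluid membranes were also obtained in \cite{WZZ} and, very recently, in \cite{Fluidic}. Closest to our work are two papers on the Stokes model in a bounded container. K\"ohne and Lengeler \cite{KL} proved local well-posedness, and Lengeler \cite{Len} proved global existence and convergence for data near a local minimizer of the bending energy. Global weak solutions are known for a phase-field approximation with fixed interface thickness \cite{DLL}. As far as we know, it has remained open whether the sharp-interface problem has a global solution of any kind for shapes far from equilibrium.

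Weak solutions with large data are available for fluids coupled to plates and shells \cite{CDEG,Gra,LR,MS}, and recent works treat the Navier slip condition up to the time of contact \cite{CKS,MR}. These theories describe the structure by its displacement from a reference configuration. A different line of work studies geometric flows without a fluid. Kuwert and Sch\"atzle \cite{KS} proved that the Willmore flow of a sphere with energy at most $8\pi$ exists globally, and Rupp \cite{Rupp} treated a volume constraint. In those flows the velocity is a local function of the curvature, up to scalar multipliers.

Our construction takes its main idea from Muha and \v{C}ani\'c \cite{MC16}, see also \cite{GGCC,MC13}. They split each time step into a structure sub-problem with no fluid load and a fluid sub-problem on the updated, frozen domain. Each sub-problem has its own energy inequality. They also treat the energy lost in the structure step as a source of additional estimates.

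In the present work the membrane has no mass, and its unloaded motion is a relaxation. We run the Willmore flow until the elastic force has $L^2$ norm at most $R$. This makes an explicit fluid step possible, with a step size depending only on $R$. The energy lost in the relaxation shows that all structure steps together move the membrane by $O(1/R)$, so they disappear in the limit $R\to\infty$.

The main difficulty is the passage to the limit. The elastic force is quadratic in the curvature even in weak form, while the energy bounds the curvature only in $L^2$. Moreover, the tension which enforces inextensibility does not appear in the energy balance. We overcome both difficulties by the estimate
\[
\max_\Gamma|A|\le C(1+\text{viscous dissipation}),
\]
where $A$ is the shape operator (Theorem~\ref{curv}). Its last step, which excludes a small Willmore bubble by inversion and Bryant's theorem, is the argument of \cite{KS}. The new part is the control of the fluid load and the tension at the scale of the bubble, uniformly over shapes which may degenerate. We apply the estimate at each fixed time along a time-dependent subsequence, a device familiar from other interface problems, e.g.\ \cite{AR}.

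\section{Problem description}
By a \emph{sphere} we mean a subset $\Gamma\subset\R^3$ homeomorphic to $S^2$. A smooth sphere is thus embedded, and need not be round. We write $\Omega$ for the enclosed region, $\chi$ for its characteristic function, and $|\Gamma|$, $|\Omega|$ for area and volume. If $\Gamma$ is of class $C^2$, then $\nu$ is the outer normal and
\[
P=I-\nu\otimes\nu,\qquad A=\nabla_\Gamma\nu,\qquad H=\operatorname{tr}A,\qquad \Ao=A-\tfrac12HP .
\]

{\bf The structure.} We choose units in which the bending energy is the Willmore energy
\[
W(\Gamma)=\frac14\int_\Gamma H^2 .
\]
Recall that $W\ge4\pi$, and that $\int_\Gamma|A|^2=4W-8\pi$ by the Gauss-Bonnet theorem. The $L^2$ gradient of $W$ is
\[
G=-\tfrac12\big(\Delta_\Gamma H+|\Ao|^2H\big).
\]
When a smooth sphere is carried by a vector field $\varphi$, its area element changes at the rate $\dv_\Gamma\varphi$, and $H$ changes at the rate $-\nu\cdot\Delta_\Gamma\varphi-2A:\nabla\varphi$. Since $\Delta_\Gamma\varphi=P:\nabla^2\varphi-H\partial_\nu\varphi$, the derivative of $W$ is
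\begin{equation}\label{firstvar}
\int_\Gamma G\,\varphi\cdot\nu=\int_\Gamma\Big(-\tfrac12H\nu\cdot(P:\nabla^2\varphi)+\tfrac12H^2\nu\cdot\partial_\nu\varphi-HA:\nabla\varphi+\tfrac14H^2\dv_\Gamma\varphi\Big).
\end{equation}
The membrane also carries the stress $2\mu_\Gamma\D_\Gamma u+qP$. Here $\mu_\Gamma\ge0$ is its viscosity, $q$ is the unknown tension, $\D u$ is the symmetrized gradient of the velocity, and $\D_\Gamma u=P(\D u)P$.

{\bf The fluid.} The fluid fills $\R^3\setminus\Gamma(t)$ and is at rest at infinity. Its stress is $\sigma=2\mu\D u-pI$, where $\mu$ equals a constant $\mu_i>0$ in $\Omega(t)$ and a constant $\mu_e>0$ outside.

{\bf The coupling conditions.} The membrane moves with the fluid and preserves area locally, and the forces acting on it are in balance. Let $[\,\cdot\,]$ denote the outer minus the inner trace, and let $V$ be the normal velocity of $\Gamma(t)$. The full problem is to find $\Gamma(t)$, $u$, $p$ and $q$ such that
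\begin{equation}\label{problem}
\begin{aligned}
\dv\sigma=0,\quad \dv u&=0&&\text{in }\R^3\setminus\Gamma(t),\\
[u]=0,\quad V=u\cdot\nu,\quad\dv_\Gamma u&=0&&\text{on }\Gamma(t),\\
[\sigma]\nu+\dv_\Gamma(2\mu_\Gamma\D_\Gamma u+qP)&=G\nu&&\text{on }\Gamma(t),\\
\Gamma(0)&=\Gamma_0 .
\end{aligned}
\end{equation}
The initial surface $\Gamma_0$ is a smooth sphere with $W(\Gamma_0)<8\pi$. We set
\[
a=|\Gamma_0|,\qquad v=|\Omega_0|,\qquad \delta=\tfrac12\big(8\pi-W(\Gamma_0)\big).
\]
A round sphere is a stationary solution with $u=0$. In the proofs we therefore assume that $\Gamma_0$ is not round, that is, $a^3>36\pi v^2$. Constants $C$ depend only on $\Gamma_0$ and the viscosities.

\section{Weak formulation}
\subsection{A formal energy inequality}
Smooth solutions of \eqref{problem} conserve area and volume. Multiplying the Stokes equations by $u$ and integrating by parts gives
\[
\frac{d}{dt}W(\Gamma(t))+\Dis_{\Gamma(t)}(u)=0,\qquad
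\Dis_\Gamma(u)=\int_{\R^3}2\mu|\D u|^2+\int_\Gamma2\mu_\Gamma|\D_\Gamma u|^2 .
\]
This suggests the velocity space
\[
\V=\{u\in L^6(\R^3;\R^3):\nabla u\in L^2,\ \dv u=0\},
\]
with norm $\|\nabla u\|_{L^2}=\sqrt2\,\|\D u\|_{L^2}$. It also suggests working with spheres of energy below $8\pi$.

\subsection{Geometry of the admissible interfaces}
We use the following published results.

\begin{theorem}\label{known}
\begin{enumerate}
\item[(A)] {\rm\cite{LY,KuLi}} Let $f\in W^{2,2}(S^2;\R^3)$ be conformal, with $|df|$ between two positive constants. If its Willmore energy is below $8\pi$, then $f$ is injective. In particular, a smooth immersion of $S^2$ with $W<8\pi$ is an embedding.
\item[(B)] {\rm\cite{Top}} The intrinsic diameter of a smooth sphere is at most an absolute constant times $\int_\Gamma|H|$.
\item[(C)] {\rm\cite{LS}, extending \cite{DM}} A smooth sphere with area $4\pi$ and $W\le8\pi-\delta$ has, after a translation, a conformal parametrization $f:S^2\to\Gamma$ with $\|f\|_{W^{2,2}}+\|\log|df|\|_{L^\infty}\le C(\delta)$.
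\item[(D)] {\rm\cite{KS}} The Willmore flow $V=-G$ of a smooth immersion of $S^2$ in $\R^3$ with $W\le8\pi$ exists smoothly for all time.
\item[(E)] {\rm\cite[\S\S4--5]{KS}} Let $\Sigma\subset\R^3$ be a smooth, properly embedded, noncompact surface with $G=0$, $\int_\Sigma|A|^2<\infty$ and $\limsup_{s\to\infty}|\Sigma\cap B_s|/(\pi s^2)<2$. If $J$ is an inversion centered at a point off $\Sigma$, then the closure of $J(\Sigma)$ is a smooth closed surface with $G=0$.
\item[(F)] {\rm\cite{Bry}} A smooth sphere with $G=0$ and $W<8\pi$ is round.
\end{enumerate}
\end{theorem}

The next lemma collects consequences of Simon's monotonicity identity \cite{Sim}. We denote by $u_\eta$ the standard mollification of $u$ at scale $\eta$.

\begin{lemma}\label{geom}
Let $\Gamma$ be a smooth sphere with $W(\Gamma)\le8\pi$.
\begin{enumerate}
\item For every ball $B_s$ of radius $s$ we have $|\Gamma\cap B_s|\le Cs^2$ and
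\begin{equation}\label{mono}
\frac{|\Gamma\cap B_s|}{s^2}-\frac1{2s}\int_{\Gamma\cap B_s}|H|\le\frac{W(\Gamma)}4 .
\end{equation}
\item If $|\Gamma|\le a+1$, then for $u\in\V$ and $0<\eta\le1$,
\begin{equation}\label{trace}
\|u\|_{L^2(\Gamma)}\le C\|\nabla u\|_{L^2},\qquad\|u-u_\eta\|_{L^2(\Gamma)}\le C\eta^{1/2}\|\nabla u\|_{L^2}.
\end{equation}
\item There is $\rho=\rho(\delta)\in(0,1/20)$ with the following property. Suppose that $W(\Gamma)\le8\pi-\delta$ and $|A|\le1$. For $x\in\Gamma$ take orthonormal coordinates $(y',y_3)$ centered at $x$ with horizontal tangent plane, and let $Z_x=\{|y'|<\rho,\ |y_3|<\rho\}$. Then $\Gamma_x:=\Gamma\cap Z_x$ is the graph of a function $h$ on $\{|y'|<\rho\}$ with $h(0)=0$, $\nabla h(0)=0$ and $|\nabla^2h|\le2$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Center the ball at $0$ and insert $X=x/\max(|x|,s)^2$ in $\int_\Gamma\dv_\Gamma X=\int_\Gamma HX\cdot\nu$. With $b=x\cdot\nu/|x|^2$ this gives
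\[
\frac{2|\Gamma\cap B_s|}{s^2}-\frac1{s^2}\int_{\Gamma\cap B_s}Hx\cdot\nu=\int_{\Gamma\setminus B_s}(Hb-2b^2)\le\frac18\int_\Gamma H^2,
\]
which implies \eqref{mono}. The area bound follows by the Cauchy-Schwarz inequality.

2. The Poincar\'e inequality gives $|u_\eta-u_{\eta/2}|^2(x)\le C\eta^{-1}\int_{B_\eta(x)}|\nabla u|^2$. By Fubini's theorem and the area bound, $\|u_\eta-u_{\eta/2}\|^2_{L^2(\Gamma)}\le C\eta\|\nabla u\|_{L^2}^2$. Summing over dyadic scales gives the second inequality. The first follows because $\|u_1\|_{L^\infty}\le C\|u\|_{L^6}$.

3. Since $|A|\le1$, there is an absolute $s_0>0$ such that the intrinsic ball of radius $2s_0$ about $x$ lies in a graph of the stated kind. Intrinsic balls of radius $s\le s_0$ have area at least $\pi s^2(1-Cs)$. Suppose that some $y\in\Gamma\cap B_{2\rho}(x)$ is not on this graph. Then the intrinsic balls of radius $s$ about $x$ and $y$ are disjoint subsets of $B_{s+2\rho}(x)$, and \eqref{mono} gives
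\[
2\pi s^2(1-Cs)(1-s-2\rho)\le(2\pi-\delta/4)(s+2\rho)^2 .
\]
This is false if we choose first $s$ and then $\rho$ small in terms of $\delta$.
\end{proof}

\begin{lemma}\label{weakcomp}
Let $\Gamma_k$ be smooth spheres in a fixed ball, with $W(\Gamma_k)\le8\pi-\delta$, $|\Gamma_k|\to a$ and $|\Omega_k|\to v$. Then a subsequence has conformal parametrizations $f_k$, bounded in $W^{1,\infty}$, which converge weakly in $W^{2,2}$ to an injective conformal map $f$ with $|df|$ bounded below. The sphere $\Gamma=f(S^2)$ has area $a$, and $\chi_k\to\chi$ in $L^1(\R^3)$.
\end{lemma}
\begin{proof}
By (C) we may assume that $f_k\to f$ weakly in $W^{2,2}$ and uniformly, that $df_k\to df$ almost everywhere, and that $|df_k|$ lies between fixed positive constants. So $f$ is conformal, obeys the same bounds, and has area $a$. The energy $\frac12\int_{S^2}|\Delta f|^2/|df|^2$ is lower semicontinuous under this convergence, so $f$ is injective by (A).

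By the Jordan-Brouwer theorem, the complement of the null set $\Gamma$ has two components, each with boundary $\Gamma$. Orient $f_k$ by the outer normal, so that $\chi_k(x)$ is the winding number of $f_k$ about $x$. For $x\notin\Gamma$ it converges to the winding number of $f$, which is constant on $\Omega$ and zero outside. This constant is $1$ because $v>0$.
\end{proof}

The mean tension can be detected only by a volume preserving deformation which changes the area. The next lemma provides one uniformly.

\begin{lemma}\label{nondeg}
There is $c_0\in(0,\min\{1/2,v/2\})$ with the following property. Let $\C$ be the class of smooth spheres with
\[
W(\Gamma)\le8\pi-\delta,\qquad\big||\Gamma|-a\big|+\big||\Omega|-v\big|\le c_0 .
\]
For every $\Gamma\in\C$ there is a divergence-free $\varphi\in C_c^\infty(\R^3;\R^3)$ with $\|\varphi\|_{C^2}+\|\nabla\varphi\|_{L^2}\le1$ and $\int_\Gamma\dv_\Gamma\varphi\ge c_0$.
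\end{lemma}
\begin{proof}
Otherwise, by (B) and after translations, there is a sequence as in Lemma~\ref{weakcomp} for which $\int_{\Gamma_k}\dv_{\Gamma_k}\varphi\to0$ for every divergence-free $\varphi\in C_c^\infty$. For arbitrary $\varphi\in C_c^\infty$,
\[
\int_{\Gamma_k}\dv_{\Gamma_k}\varphi=-\int_{S^2}\Delta f_k\cdot\varphi(f_k)\ \longrightarrow\ L(\varphi):=-\int_{S^2}\Delta f\cdot\varphi(f).
\]
The finite measure $L$ vanishes on divergence-free fields, so it is the gradient of a function in $BV_{\rm loc}(\R^3)$. This function is constant on each of the two components of $\R^3\setminus\Gamma$. Hence, for some constant $c$,
\[
L(\varphi)=c\int_\Omega\dv\varphi=c\int_{S^2}\varphi(f)\cdot(\partial_1f\times\partial_2f).
\]
The derivatives refer to an oriented orthonormal frame, and the last equality is the limit of the divergence theorem on $\Omega_k$. Since $f$ is injective, the fields $\varphi(f)$ are dense in $C(S^2;\R^3)$. Therefore $-\Delta f=c\,\partial_1f\times\partial_2f$. The right-hand side is bounded, so $f$ is smooth by elliptic regularity. Thus $\Gamma$ is a smooth sphere of constant mean curvature, and it is round by Hopf's theorem. This contradicts $a^3>36\pi v^2$.
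\end{proof}

\subsection{Definition of a weak solution}
Let $\Gamma$ be a $C^2$ sphere. For $u\in\V$ the surface strain is defined as a distribution by
\begin{equation}\label{strain}
\langle\D_\Gamma u,M\rangle=-\int_\Gamma u\cdot\dv_\Gamma(PMP)
\end{equation}
for symmetric matrix fields $M\in C^1(\R^3)$, and $\dv_\Gamma u$ is its trace. The test space is
\[
\Q(\Gamma)=\{\varphi\in\V:\ \varphi|_\Gamma\in H^1(\Gamma)\}.
\]
A sphere is \emph{of class $W^{3,4}$} if it is locally the graph of a $W^{3,4}$ function. It is then of class $C^{2,1/2}$.

\begin{definition}\label{flow}
Let $\Gamma$ be a sphere of class $W^{3,4}$. We call $u\in\V$ a \emph{flow induced by $\Gamma$} if $\dv_\Gamma u=0$, $\mu_\Gamma\D_\Gamma u\in L^2(\Gamma)$, and there is $q\in L^2(\Gamma)$ such that for all $\varphi\in\Q(\Gamma)$
\begin{equation}\label{weak}
\int_{\R^3}2\mu\D u:\nabla\varphi+\int_\Gamma(2\mu_\Gamma\D_\Gamma u+qP):\nabla_\Gamma\varphi
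+\frac12\int_\Gamma\Big(\nabla_\Gamma H\cdot\nabla_\Gamma(\varphi\cdot\nu)-|\Ao|^2H\,\varphi\cdot\nu\Big)=0 .
\end{equation}
\end{definition}

The last integral is $\int_\Gamma G\,\varphi\cdot\nu$ in weak form. The pressure is recovered in each phase in the usual way, and its additive constant in $\Omega$ is fixed by the normal force balance.

We will use the following standard fact \cite[Ch.~III]{Galdi}. On a bounded Lipschitz domain, boundary data in $H^{1/2}$ with zero flux have a divergence-free $H^1$ extension, with a linear bound.

\begin{lemma}\label{unique}
A sphere of class $W^{3,4}$ induces at most one flow.
\end{lemma}
\begin{proof}
Let $z$ be the difference of two induced flows. We first find $X_j\in C^1(\Gamma;\R^3)$ with $X_j\to z$ in $H^{1/2}(\Gamma)$ and
\[
\dv_\Gamma X_j\to\dv_\Gamma z,\qquad\mu_\Gamma\D_\Gamma X_j\to\mu_\Gamma\D_\Gamma z\qquad\text{in }L^2(\Gamma).
\]
Multiplication by a cutoff keeps these two quantities in $L^2$, so we may work in a chart $f$ with metric $g$. With $Y_i=z\cdot\partial_if$ we have
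\[
2(\D_\Gamma z)_{ij}=\partial_iY_j+\partial_jY_i-2z\cdot\partial_i\partial_jf,\qquad
\sqrt g\,\dv_\Gamma z=\partial_i(\sqrt g\,g^{ij}Y_j)+\sqrt g\,Hz\cdot\nu .
\]
If $\mu_\Gamma>0$ we mollify $Y_i$ and $z\cdot\nu$. If $\mu_\Gamma=0$ we mollify $\sqrt g\,g^{ij}Y_j$ and $z\cdot\nu$. These components are related to $z$ by invertible $C^1$ matrices, and mollification commutes with the displayed derivatives. This gives the fields $X_j$.

After subtracting multiples of $\nu$ which tend to zero, we may assume that $X_j$ has zero flux. Extend $X_j-z$ to both sides of $\Gamma$ as a divergence-free field with small norm, and add $z$. We obtain $\varphi_j\in\Q(\Gamma)$ with trace $X_j$ and $\varphi_j\to z$ in $\V$. Testing the difference of the two identities \eqref{weak} with $\varphi_j$ gives $\Dis_\Gamma(z)=0$ in the limit.
\end{proof}

\begin{definition}\label{sol}{\bf(Weak solution)}
A global weak solution of \eqref{problem} consists of spheres $\Gamma(t)$, $t\ge0$, and a velocity $u\in L^2(0,\infty;\V)$ such that:
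\begin{enumerate}
\item $\chi\in C([0,\infty);L^1(\R^3))$, and for all $t\ge0$ and $\psi\in C_c^1(\R^3)$,
\begin{equation}\label{transport}
\int_{\Omega(t)}\psi-\int_{\Omega_0}\psi=\int_0^t\int_{\Omega(s)}u\cdot\nabla\psi\,dx\,ds;
\end{equation}
\item for almost every $t$, the sphere $\Gamma(t)$ is of class $W^{3,4}$ and $u(t)$ is the flow induced by it.
\end{enumerate}
\end{definition}

\section{Main result}
\begin{theorem}\label{main}{\bf(Main result)}
Let $\mu_i,\mu_e>0$ and $\mu_\Gamma\ge0$. Let $\Gamma_0\subset\R^3$ be a smooth embedded sphere with $W(\Gamma_0)<8\pi$. Then problem \eqref{problem} has a global weak solution with the following properties.
\begin{enumerate}
\item For every $t\ge0$, $\Gamma(t)$ is the image of an injective Lipschitz map of $S^2$, with $|\Gamma(t)|=a$ and $|\Omega(t)|=v$.
\item For $s=0$ and almost every $s>0$, and for almost every $t>s$,
\begin{equation}\label{EI}
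W(\Gamma(t))+\int_s^t\Dis_{\Gamma}(u)\le W(\Gamma(s)).
\end{equation}
\item $\int_0^t\max_{\Gamma(s)}|A|\,ds\le C(1+t)$ for all $t>0$.
\item There are times $t_j\to\infty$ such that translates of $\Gamma(t_j)$ converge in $C^2$ to a smooth sphere of area $a$ and volume $v$. This sphere solves the shape equation $G+\lambda_1H=\lambda_2$ with constants $\lambda_1,\lambda_2$.
\end{enumerate}
\end{theorem}

No closeness to an equilibrium and no bound on the initial curvature is required. By a theorem of Schygulla \cite{Sch}, every reduced volume $6\sqrt\pi\,v/a^{3/2}\in(0,1]$ is attained by smooth spheres with $W<8\pi$.

The proof has three parts. Section~\ref{approx} constructs approximate solutions by splitting. Section~\ref{conv} proves that the approximate interfaces converge at every time, and that they are compact in $C^2$ whenever the dissipation is bounded. Section~\ref{limit} identifies the limit.

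\section{Approximate solutions}\label{approx}
\subsection{Operator splitting scheme}
The scheme depends on a large integer $R$. We set
\[
\eta=R^{-6},\qquad\varepsilon=R^{-4}.
\]
The time step $\Delta t\le R^{-3}$ is chosen in Proposition~\ref{fluidstep}. We start from $\Gamma^0=\Gamma_0$ and describe the passage from $\Gamma^n\in\C$ to $\Gamma^{n+1}$.

\medskip\noindent{\bf THE STRUCTURE SUB-PROBLEM.} Evolve $\Gamma^n$ by the Willmore flow $V=-G$ in an auxiliary time $s\ge0$. Stop at the first time $s_n\ge0$ at which $\|G\|_{L^2}\le R$, and call the resulting surface $\Gamma^{n+1/2}$. The numerical dissipation of this step is
\[
e^n=W(\Gamma^n)-W(\Gamma^{n+1/2}).
\]

\begin{proposition}\label{structstep}
For large $R$, the surface $\Gamma^{n+1/2}$ is a well-defined smooth sphere with area at most $a+1$. Moreover, $e^n\ge0$ and
\begin{equation}\label{sstep}
\big||\Gamma^{n+1/2}|-|\Gamma^n|\big|+\|\chi^{n+1/2}-\chi^n\|_{L^1}\le\frac{Ce^n}R .
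\end{equation}
\end{proposition}
\begin{proof}
The flow exists by (D), and $dW/ds=-\|G\|_{L^2}^2$. Hence $s_n<\infty$, and the surfaces remain embedded by (A). Since $\|G\|_{L^2}>R$ before the stopping time,
\[
\int_0^{s_n}\|G\|_{L^2}\,ds\le\frac1R\int_0^{s_n}\|G\|_{L^2}^2\,ds=\frac{e^n}R\le\frac{8\pi}R .
\]
The area changes at a rate at most $\|H\|_{L^2}\|G\|_{L^2}\le C\|G\|_{L^2}$, so it stays below $a+1$. The surface sweeps out volume at a rate at most $\|G\|_{L^1}\le C\|G\|_{L^2}$. This proves \eqref{sstep}.
\end{proof}

\noindent{\bf THE FLUID SUB-PROBLEM.} Freeze $\Gamma=\Gamma^{n+1/2}$. Let $\V(\Gamma)$ be the Hilbert space of $u\in\V$ for which $\dv_\Gamma u$ and $\mu_\Gamma\D_\Gamma u$ belong to $L^2(\Gamma)$. It contains $\Q(\Gamma)$. Find $u^n\in\V(\Gamma)$ such that for all $\varphi\in\V(\Gamma)$
\begin{equation}\label{fsub}
\int_{\R^3}2\mu\D u^n:\D\varphi+\int_\Gamma\big(2\mu_\Gamma\D_\Gamma u^n:\D_\Gamma\varphi+q^n\dv_\Gamma\varphi\big)=-\int_\Gamma G\,\varphi\cdot\nu,
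\qquad q^n=\frac1\varepsilon\dv_\Gamma u^n .
\end{equation}
Let $X_s$ be the flow of the smooth divergence-free field $w=(u^n)_\eta$, and set
\[
\Gamma^{n+1}=X_{\Delta t}(\Gamma^{n+1/2}),\qquad
\Dis^n=\Dis_\Gamma(u^n)+\varepsilon^{-1}\|\dv_\Gamma u^n\|_{L^2(\Gamma)}^2 .
\]

\begin{proposition}\label{fluidstep}
Problem \eqref{fsub} has a unique solution, and $\Dis^n\le CR^2$. There is $\Delta t\in(0,R^{-3}]$, independent of $n$, such that $\Gamma^{n+1}$ is a smooth sphere with $|\Omega^{n+1}|=|\Omega^{n+1/2}|$ and
\begin{align}
W(\Gamma^{n+1})+\Delta t\,\Dis^n&\le W(\Gamma^{n+1/2})+C\Delta t/R,\label{f1}\\
\big||\Gamma^{n+1}|-|\Gamma^{n+1/2}|\big|&\le C\Delta t/R,\label{f2}\\
\|\chi^{n+1}-\chi^{n+1/2}\|_{L^1}&\le C\Delta t\big(\sqrt{\Dis^n}+1/R\big),\label{f3}\\
\Big|\int(\chi^{n+1}-\chi^{n+1/2})\psi-\Delta t\int\chi^{n+1/2}u^n\cdot\nabla\psi\Big|&\le C\Delta t\,\|\nabla\psi\|_{L^\infty}/R\label{f4}
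\end{align}
for all $\psi\in C_c^1(\R^3)$.
\end{proposition}
\begin{proof}
Existence and uniqueness follow from \eqref{trace} and the Lax-Milgram lemma. Taking $\varphi=u^n$ gives
\[
\Dis^n=-\int_\Gamma G\,u^n\cdot\nu\le CR\|\nabla u^n\|_{L^2}.
\]
Hence $\|\nabla u^n\|_{L^2}\le CR$ and $\Dis^n\le CR^2$. By \eqref{trace}, $\|w-u^n\|_{L^2(\Gamma)}\le CR^{-2}$. It follows that
\begin{gather*}
\int_\Gamma G\,w\cdot\nu\le-\Dis^n+\frac CR,\qquad\int_\Gamma|w|\le C\sqrt{\Dis^n},\\
\Big|\int_\Gamma\dv_\Gamma w\Big|\le\Big|\int_\Gamma\dv_\Gamma u^n\Big|+\Big|\int_\Gamma H(w-u^n)\cdot\nu\Big|\le C\sqrt{\varepsilon\Dis^n}+\frac C{R^2}\le\frac CR .
\end{gather*}

Let $K$ denote constants which may depend on $R$, but not on $n$ or $\Delta t$. We have $\|w\|_{C^3}\le K$, and so $\|X_s-{\rm id}\|_{C^2}\le Ks$ for $0\le s\le1$. At corresponding points of $\Gamma$ and $X_s(\Gamma)$, the normals and the area elements therefore differ by at most $Ks$, and the shape operators by at most $Ks(1+|A|)$. Now use \eqref{firstvar} and $\int_\Gamma(1+|A|^2)\le C$. They show that each of the integrals $\int G\,w\cdot\nu$, $\int|w|$ and $\int\dv_\Gamma w$ changes by at most $Ks$ when $\Gamma$ is replaced by $X_s(\Gamma)$. Choose $\Delta t$ with $K\Delta t\le1/R$. Integration in $s$ gives \eqref{f1}--\eqref{f3}.

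Finally, $X_s$ preserves volume, and
\[
\frac d{ds}\int_{X_s(\Omega)}\psi=\int_{X_s(\Omega)}w\cdot\nabla\psi .
\]
The sets $X_s(\Omega)$ and $\Omega$ differ by volume at most $Ks$, and $\|w-u^n\|_{L^2(\R^3)}\le C\eta R$. This gives \eqref{f4}.
\end{proof}

\subsection{Uniform estimates}
For $n\Delta t\le t<(n+1)\Delta t$ we define
\[
\Gamma_R(t)=\Gamma^{n+1/2},\qquad\chi_R(t)=\chi^{n+1/2},\qquad u_R(t)=u^n,\qquad\Dis_R(t)=\Dis^n .
\]

\begin{proposition}\label{uniform}{\bf(Uniform energy estimates)}
For large $R$ the scheme is defined for all $n\Delta t\le\sqrt R$, and all its surfaces belong to $\C$. Moreover, $\sum_ne^n\le C$, $W(\Gamma_R(0))\le W(\Gamma_0)$, and for $0\le s\le t\le\sqrt R$,
\begin{gather}
W(\Gamma_R(t))+\int_s^t\Dis_R\le W(\Gamma_R(s))+CR^{-1/2},\label{u1}\\
\big||\Gamma_R(t)|-a\big|+\big||\Omega_R(t)|-v\big|\le CR^{-1/2}.\label{u2}
\end{gather}
\end{proposition}
\begin{proof}
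Suppose that $\Gamma^0,\dots,\Gamma^n\in\C$. Summing \eqref{f1} gives
\[
W(\Gamma^{n+1})+\sum_{k\le n}\big(e^k+\Delta t\,\Dis^k\big)\le W(\Gamma_0)+CR^{-1/2}.
\]
In particular $\sum e^k\le C$. By \eqref{sstep} and \eqref{f2}, area and volume have changed by at most $CR^{-1/2}$. The constants do not depend on $n$. So for large $R$ both $\Gamma^{n+1/2}$ and $\Gamma^{n+1}$ belong to $\C$, and the induction continues. Summing from an intermediate step gives \eqref{u1}, since an incomplete step contributes at most $\Delta t\,\Dis^n\le C/R$.
\end{proof}

\section{Convergence of approximate solutions}\label{conv}
\subsection{Convergence of the domains}
\begin{lemma}\label{domains}
Along a subsequence, $\chi_R(t)\to\chi(t)$ in $L^1(\R^3)$, locally uniformly in $t\ge0$. The limit belongs to $C^{1/2}([0,\infty);L^1)$ and $\chi(0)=\chi_0$. For every $t$, it is the characteristic function of the region enclosed by a unique sphere $\Gamma(t)$, which has property 1 of Theorem~\ref{main}.
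\end{lemma}
\begin{proof}
By \eqref{sstep}, \eqref{f3} and Proposition~\ref{uniform},
\[
\|\chi_R(t)-\chi_R(s)\|_{L^1}\le C|t-s|^{1/2}+CR^{-1/2},\qquad\|\chi_R(0)-\chi_0\|_{L^1}\le C/R .
\]
So $\Omega_R(t)$ and $\Omega_R(s)$ intersect when $|t-s|$ is below a fixed constant and $R$ is large. Their diameters are bounded by (B), hence $\Gamma_R(t)\subset B_{C(1+t)}(0)$. Lemma~\ref{weakcomp} gives compactness in $L^1$ at each time, and the Arzel\`a-Ascoli argument gives the convergence. The same lemma provides $\Gamma(t)$. This sphere is the boundary of the support of $\chi(t)$, so it is unique.
\end{proof}

\subsection{Compactness}
We now estimate the curvature of a sphere in terms of the load which it carries. Let $S\in L^2(\R^3;\R^{3\times3})$, let $T=PTP\in L^2(\Gamma;\R^{3\times3})$, and let $q\in L^2(\Gamma)$. We say that a smooth sphere $\Gamma$ is \emph{balanced by} $(S,T,q)$ if
\begin{equation}\label{balance}
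\int_{\R^3}S:\nabla\varphi+\int_\Gamma(T+qP):\nabla_\Gamma\varphi+\int_\Gamma G\,\varphi\cdot\nu=0\qquad\text{for all }\varphi\in\Q(\Gamma).
\end{equation}
We put $N=\|S\|_{L^2(\R^3)}+\|T\|_{L^2(\Gamma)}$. No bound on $q$ is assumed. By \eqref{fsub}, $\Gamma^{n+1/2}$ is balanced by $(2\mu\D u^n,2\mu_\Gamma\D_\Gamma u^n,q^n)$, with $N^2\le C\Dis^n$.

\begin{theorem}\label{curv}{\bf(Curvature estimate)}
If $\Gamma\in\C$ is balanced by $(S,T,q)$, then
\[
\max_\Gamma|A|\le C(1+N^2).
\]
\end{theorem}
\begin{proof}
{\bf Step 1: rescaling and local test fields.} Let $r=1/\max|A|$. Since $8\pi\le\int_\Gamma|A|^2\le|\Gamma|/r^2$, we have $r\le C$. Translate $\Gamma$ so that the maximum is attained at $0$, and put
\[
\tilde\Gamma=\Gamma/r,\qquad\tilde S(y)=r^3S(ry),\qquad\tilde T(y)=r^2T(ry),\qquad\tilde q(y)=r^2q(ry).
\]
Then $\tilde\Gamma$ is balanced by $(\tilde S,\tilde T,\tilde q)$ and has $\max|A|=1$. Also
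\begin{equation}\label{scaled}
\|\tilde S\|_{L^2}+\|\tilde T\|_{L^2}=r^{3/2}\|S\|_{L^2}+r\|T\|_{L^2}\le CrN .
\end{equation}
Let $Z_x$ and $\tilde\Gamma_x$, for $x\in\tilde\Gamma$, be the cylinders and patches of Lemma~\ref{geom}. Set
\[
N_x=\|\tilde S\|_{L^2(Z_x)}+\|\tilde T\|_{L^2(\tilde\Gamma_x)} .
\]

The patch divides $Z_x$ into two domains. Each is uniformly bi-Lipschitz to a half cylinder and is star-shaped with respect to a ball of radius $\rho/8$. Let $X\in H_0^1(\tilde\Gamma_x;\R^3)$ have zero flux. Extended by zero, $X$ belongs to $W^{1,4/3}$, and hence to $H^{1/2}$, on the boundary of each of the two domains. Therefore $X$ is the trace of a divergence-free $\varphi\in H^1_0(Z_x)$ with $\|\nabla\varphi\|_{L^2}\le C\|X\|_{W^{1,4/3}}$. For this test function \eqref{balance} gives
\begin{equation}\label{local}
\Big|\int_{\tilde\Gamma_x}G\,X\cdot\nu+(\tilde T+\tilde qP):\nabla_{\tilde\Gamma}X\Big|\le CN_x\|X\|_{W^{1,4/3}} .
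\end{equation}

{\bf Step 2: oscillation of the tension.} Let $b\in L^2(\tilde\Gamma_x)$ have mean zero. In the graph chart $f$, solve $\partial_iY^i=b\sqrt g$ with $Y\in H_0^1$ and $\|Y\|_{H^1}\le C\|b\|_{L^2}$. The field $X=Y^i\partial_if/\sqrt g$ is tangential, its surface divergence is $b$, and $\|X\|_{H^1}\le C\|b\|_{L^2}$. The bending force drops out of \eqref{local} for this field. Writing $\tilde q_x$ for the mean of $\tilde q$ over $\tilde\Gamma_x$, we obtain
\[
\|\tilde q-\tilde q_x\|_{L^2(\tilde\Gamma_x)}\le CN_x .
\]
If $|x-y|\le\rho/2$, the two patches overlap in a set of area at least $c\rho^2$. Hence $|\tilde q_x-\tilde q_y|\le C(N_x+N_y)$.

Join $0$ to an arbitrary $x\in\tilde\Gamma$ by points $x_0,\dots,x_m\in\tilde\Gamma$ with $|x_i-x_{i+1}|\le\rho/2$ and with $m$ minimal. By (B) the intrinsic diameter of $\tilde\Gamma$ is at most $C/r$, so $m+1\le C/r$. By minimality, $|x_i-x_j|>\rho/2$ whenever $|i-j|\ge2$. The cylinders $Z_{x_i}$ thus have bounded overlap, and \eqref{scaled} gives
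\[
|\tilde q_x-\tilde q_0|\le C\sum_iN_{x_i}\le C(m+1)^{1/2}\Big(\sum_iN_{x_i}^2\Big)^{1/2}\le Cr^{1/2}N .
\]
Consequently,
\begin{equation}\label{osc}
\|\tilde q-\tilde q_0\|_{L^2(\tilde\Gamma_x)}\le Cr^{1/2}N\qquad\text{for all }x\in\tilde\Gamma .
\end{equation}

{\bf Step 3: the mean tension.} The surface $\tilde\Gamma$ is covered by at most $Cr^{-2}$ patches. With $q_0=r^{-2}\tilde q_0$, estimate \eqref{osc} yields
\[
\|q-q_0\|_{L^1(\Gamma)}=\|\tilde q-\tilde q_0\|_{L^1(\tilde\Gamma)}\le Cr^{-3/2}N .
\]
Test \eqref{balance} on the original surface with the field of Lemma~\ref{nondeg}. The bending term is bounded by \eqref{firstvar} and the energy bound. So $c_0|q_0|\le C(1+r^{-3/2}N)$. Together with \eqref{scaled} and \eqref{osc}, this shows that
\begin{equation}\label{beta}
\|\tilde q\|_{L^2(\tilde\Gamma_x)}+N_x\le C\beta\quad\text{for all }x\in\tilde\Gamma,\qquad\text{where }\beta:=r^2+r^{1/2}N .
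\end{equation}

{\bf Step 4: local regularity.} Take $X=\xi\nu$ in \eqref{local}, where $\xi\in H_0^1(\tilde\Gamma_x)$ has mean zero. The surface stress is tangential, so
\[
(\tilde T+\tilde qP):\nabla_{\tilde\Gamma}(\xi\nu)=\xi\,(\tilde T+\tilde qP):A .
\]
By \eqref{beta} and $|A|\le1$ we get $|\int G\xi|\le C\beta\|\xi\|_{W^{1,4/3}}$.

To remove the mean value condition, fix a function $\xi_x$ supported in the patch, with integral one and with bounded $C^2$ norm in the graph chart. Put
\[
c_x=\int G\xi_x=-\frac12\int\big(H\Delta_{\tilde\Gamma}\xi_x+|\Ao|^2H\xi_x\big).
\]
Applying the previous bound to $\xi-\xi_x\int\xi$, we find
\begin{equation}\label{almost}
\|G-c_x\|_{W^{-1,4}(\tilde\Gamma_x)}\le C\beta,\qquad|c_x|\le C\|A\|_{L^2(\tilde\Gamma_x)} .
\end{equation}
Thus $\Delta_{\tilde\Gamma}H=-2G-|\Ao|^2H$ is bounded in $W^{-1,4}$ by $C(1+\beta)$. The metric is uniformly Lipschitz in the chart, and $|H|\le2$. The interior $L^p$ estimate for equations in divergence form bounds $H$ in $W^{1,4}$ on a smaller disc. We then differentiate the mean curvature equation for $h$ and apply the interior $W^{2,4}$ estimate to $\nabla h$. The result is
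\begin{equation}\label{W34}
\|h\|_{W^{3,4}(|y'|<\rho/2)}\le C(1+\beta).
\end{equation}

{\bf Step 5: exclusion of a bubble.} Suppose that the theorem fails. Then there is a sequence $\Gamma_k\in\C$ with $r_k(1+N_k^2)\to0$, and hence $\beta_k\to0$. By Lemma~\ref{geom} and \eqref{W34}, a subsequence of $\tilde\Gamma_k$ converges locally in $C^2$, with multiplicity one, to a properly embedded surface $\Sigma'$. Let $\Sigma$ be the component through $0$. Then $|A(0)|=1$ and $\int_{\Sigma'}|A|^2\le24\pi$. The surface $\Sigma$ is not compact, because $\tilde\Gamma_k$ is connected and its area tends to infinity.

By \eqref{almost} and the weak convergence of the mean curvatures in $W^{1,4}$, the distribution $G$ is locally constant on $\Sigma$. So $G=c$ on $\Sigma$, and Schauder estimates show that $\Sigma$ is smooth. The second bound in \eqref{almost} gives $|c|\le C\|A\|_{L^2(\Sigma'\cap B_{3\rho}(x))}$ for every $x\in\Sigma$. Letting $x\to\infty$ shows that $c=0$.

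Inequality \eqref{mono} passes to $\Sigma'$ for almost every $s$, with right-hand side $2\pi-\delta/4$. Since $H\in L^2(\Sigma')$ and the area grows at most quadratically, $s^{-1}\int_{\Sigma'\cap B_s}|H|\to0$ as $s\to\infty$. Hence $\Sigma$ satisfies the hypotheses of (E). Let $J$ be an inversion centered off $\Sigma'$, and let $\bar\Sigma$ be the closure of $J(\Sigma)$. It is a smooth closed surface with $G=0$. By local $C^2$ convergence and the M\"obius invariance of $W$ on closed surfaces,
\[
W(\bar\Sigma)\le\liminf_kW(J(\tilde\Gamma_k))\le8\pi-\delta .
\]
Every compact subdomain of $\Sigma$ embeds in the sphere $\tilde\Gamma_k$ for large $k$, so $\bar\Sigma$ has genus zero. By (F) it is round. Then $\Sigma$ is a plane, which contradicts $|A(0)|=1$.
\end{proof}

\begin{corollary}\label{compact}{\bf(Compactness)}
Let $\Gamma_k\in\C$ lie in a fixed ball and be balanced by $(S_k,T_k,q_k)$, with $\sup_kN_k<\infty$. Then, along a subsequence, there are a sphere $\Gamma$ of class $W^{3,4}$ and $C^2$ diffeomorphisms $\Phi_k$ of $\R^3$, equal to the identity outside a fixed ball, such that
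\[
\Phi_k(\Gamma)=\Gamma_k,\qquad\Phi_k\to{\rm id}\ \text{in }C^2,\qquad
\sup_k\big(\|H_k\circ\Phi_k\|_{W^{1,4}(\Gamma)}+\|q_k\circ\Phi_k\|_{L^2(\Gamma)}\big)<\infty .
\]
\end{corollary}
\begin{proof}
By Theorem~\ref{curv}, $r_k$ is bounded below, and $\beta_k$ is bounded above. So \eqref{beta} bounds $q_k$ in $L^2(\Gamma_k)$. By Lemma~\ref{geom} and \eqref{W34}, the surfaces are single graphs in cylinders of a fixed size, with uniform $W^{3,4}$ bounds. A subsequence therefore converges in $C^2$ to a sphere $\Gamma$ of class $W^{3,4}$.

Choose a smooth surface $\Gamma_*$ close to $\Gamma$ in $C^2$, with normal $\nu_*$. Then $\Gamma$ and $\Gamma_k$ are normal graphs over $\Gamma_*$ with small heights $h$ and $h_k\to h$ in $C^2$. In a tubular neighborhood of $\Gamma_*$ set
\[
\Phi_k(y+s\nu_*)=y+\big(s+\kappa(s)(h_k-h)(y)\big)\nu_*,
\]
where $\kappa$ is a cutoff equal to $1$ on the range of $h$.
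\end{proof}

\section{The limiting problem}\label{limit}
\subsection{Test functions and the limit at a fixed time}
The test space depends on the interface. We transfer test functions from the limiting interface to the approximate ones by the Piola transform.

\begin{proposition}\label{fixedtime}
Let $\Gamma_k\in\C$ lie in a fixed ball. Let $u_k$ solve \eqref{fsub} on $\Gamma_k$ with $\varepsilon=\varepsilon_k\to0$, and suppose that the dissipations $\Dis_k$ are bounded. Then, along a subsequence, $\Gamma_k\to\Gamma$ as in Corollary~\ref{compact}, and $u_k\rightharpoonup u$ in $\V$. The limit $u$ is the flow induced by $\Gamma$, and $\Dis_\Gamma(u)\le\liminf\Dis_k$.
\end{proposition}
\begin{proof}
Put $T_k=2\mu_\Gamma\D_{\Gamma_k}u_k$. By Corollary~\ref{compact} we may assume that $u_k\rightharpoonup u$ in $\V$ and
\[
T_k\circ\Phi_k\rightharpoonup T,\quad q_k\circ\Phi_k\rightharpoonup q\quad\text{in }L^2(\Gamma),\qquad
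H_k\circ\Phi_k\rightharpoonup H\quad\text{in }H^1(\Gamma).
\]
Compactness of the trace gives $u_k\circ\Phi_k\to u$ in $L^2(\Gamma)$. The normals converge in $C^1$, so we can pass to the limit in \eqref{strain}. This shows that $T=2\mu_\Gamma\D_\Gamma u$. Since $\dv_{\Gamma_k}u_k=\varepsilon_kq_k$, it also shows that $\dv_\Gamma u=0$.

Given $\varphi\in\Q(\Gamma)$, define $\varphi_k$ by
\[
\varphi_k\circ\Phi_k=M_k\varphi,\qquad M_k=(\det\nabla\Phi_k)^{-1}\nabla\Phi_k .
\]
This field is divergence-free, and $M_k\to I$ in $C^1$. Hence $\varphi_k\in\Q(\Gamma_k)$, $\varphi_k\to\varphi$ in $\V$, and $\varphi_k\circ\Phi_k\to\varphi$ in $H^1(\Gamma)$.

Insert $\varphi_k$ in \eqref{fsub}, write the bending term as in \eqref{weak}, and pull the surface integrals back to $\Gamma$. The viscosities converge boundedly almost everywhere, and the shape operators converge uniformly. Every term is thus a product of a weakly and a strongly convergent factor, and the limit is \eqref{weak}. The bound on the dissipation follows from weak lower semicontinuity.
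\end{proof}

\subsection{Proof of the main result}
We work along the subsequence of Lemma~\ref{domains}, which already gives property 1. Let
\[
\Dis_*(t)=\liminf_{R\to\infty}\Dis_R(t).
\]
By \eqref{u1} and Fatou's lemma, $\int_0^\infty\Dis_*\le W(\Gamma_0)$.

{\bf The velocity.} Fix $t$ with $\Dis_*(t)<\infty$. Proposition~\ref{fixedtime} applies to every subsequence along which $\Dis_R(t)$ is bounded. The limiting surface encloses $\Omega(t)$, so it equals $\Gamma(t)$. Hence $\Gamma(t)$ is of class $W^{3,4}$ and induces a flow $u(t)$, which is unique by Lemma~\ref{unique}. As the limits do not depend on the subsequence,
\begin{equation}\label{bounded}
\Gamma_R(t)\to\Gamma(t)\ \text{in }C^2,\qquad u_R(t)\rightharpoonup u(t)\ \text{in }\V
\end{equation}
along \emph{every} subsequence with bounded $\Dis_R(t)$. Proposition~\ref{fixedtime} and Theorem~\ref{curv} also give
\begin{equation}\label{pointwise}
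\Dis_{\Gamma(t)}(u(t))\le\Dis_*(t),\qquad\max_{\Gamma(t)}|A|\le C(1+\Dis_*(t)).
\end{equation}

The first index $R\ge j$ with $\Dis_R(t)\le\Dis_*(t)+1$ is a measurable function of $t$. By \eqref{bounded}, the functions $u(t)$, $W(\Gamma(t))$ and $\max_{\Gamma(t)}|A|$ are therefore measurable. So is the dissipation, because its surface part is a supremum of countably many measurable functions, by \eqref{strain}. Now \eqref{pointwise} gives $u\in L^2(0,\infty;\V)$ and property 3.

{\bf Convergence in time.} Let $\ell\in\V'$ and $\Lambda>0$. By \eqref{bounded},
\[
{\bf 1}_{\{\Dis_R(t)\le\Lambda\}}\Big(|\ell(u_R(t)-u(t))|+|W(\Gamma_R(t))-W(\Gamma(t))|\Big)\to0\quad\text{for a.e. }t.
\]
By \eqref{u1}, the set of times with $\Dis_R>\Lambda$ has measure at most $C/\Lambda$. Hence $\ell(u_R)\to\ell(u)$ and $W(\Gamma_R)\to W(\Gamma)$ in measure on bounded intervals. Since $u_R$ is bounded in $L^2(0,t;\V)$, it follows that $u_R\rightharpoonup u$ in this space for every $t$.

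{\bf The kinematic condition.} Summing \eqref{sstep} and \eqref{f4}, and using $\sum e^n\le C$, we obtain
\[
\Big|\int(\chi_R(t)-\chi_0)\psi-\int_0^t\int\chi_Ru_R\cdot\nabla\psi\Big|\le\frac{C(1+t)}R\|\psi\|_{C^1}.
\]
Here $\chi_R$ converges strongly and $u_R$ weakly, so \eqref{transport} holds. Thus $(\Gamma,u)$ is a global weak solution.

{\bf The energy inequality.} Pass to a further subsequence along which $W(\Gamma_R(t))\to W(\Gamma(t))$ for almost every $t$. The bounds \eqref{pointwise} remain valid if $\Dis_*$ is computed along this subsequence. Then \eqref{EI} follows from \eqref{u1} and Fatou's lemma. For $s=0$ we use $W(\Gamma_R(0))\le W(\Gamma_0)$.

{\bf Large times.} Choose $t_j\to\infty$ with $\Dis_*(t_j)\to0$. By \eqref{bounded} there are $R_j\to\infty$ such that $\Dis_{R_j}(t_j)\to0$ and $\Gamma_{R_j}(t_j)$ is the image of $\Gamma(t_j)$ under a diffeomorphism within $1/j$ of the identity in $C^2$. Translate these surfaces into a fixed ball and apply Proposition~\ref{fixedtime}. A subsequence converges in $C^2$ to a sphere $\Gamma_\infty$ of area $a$ and volume $v$ whose induced flow is zero.

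Every $H^1$ field on $\Gamma_\infty$ with zero flux is the trace of a test function. Tangential fields in \eqref{weak} show that $q$ is constant. Normal fields then show that $G+qH$ is constant. By Schauder estimates $\Gamma_\infty$ is smooth. This proves property 4 and completes the proof of Theorem~\ref{main}.\qed

\section{Conclusions}
We have constructed global weak solutions for an inextensible vesicle in a three-dimensional Stokes fluid, starting from any smooth sphere with Willmore energy below $8\pi$. The splitting separates two tasks. The structure step supplies smooth interfaces with a bounded force, and its numerical dissipation shows that it has no effect in the limit. The fluid step supplies an exact force balance, from which we bound the curvature and the tension by the physical dissipation.

We have not proved uniqueness, smoothness at the exceptional times, or convergence as $t\to\infty$ without passing to a subsequence. The result does not cover walls, spontaneous curvature or higher genus. The threshold $8\pi$ excludes self-contact and Willmore bubbles, and we do not know what happens above it. Fluid inertia would require a further idea, because the load on the membrane would then contain an acceleration which the dissipation does not control at a fixed time.

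\end{document}
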